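\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[T1]{fontenc}

\numberwithin{equation}{subsection}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}

\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\diag}{diag}
\def\Z{\mathbb Z}
\def\Q{\mathbb Q}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\Gm{\mathbb G_m}
\def\cO{\mathcal O}
\def\cA{\mathcal A}
\def\cB{\mathcal B}
\def\cE{\mathcal E}
\def\cH{\mathcal H}
\def\cI{\mathcal I}
\def\cL{\mathcal L}
\def\cP{\mathcal P}
\def\cS{\mathcal S}
\def\fa{\mathfrak a}
\def\fm{\mathfrak m}
\def\fn{\mathfrak n}
\def\fp{\mathfrak p}
\def\fP{\mathfrak P}
\def\U{{\rm U}}
\def\SU{{\rm SU}}
\def\PU{{\rm PU}}
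\def\SO{{\rm SO}}
\def\PO{{\rm PO}}
\def\GL{{\rm GL}}

\title[Congruence subgroups and RFRS towers]{On the homology of congruence subgroups of unitary groups and RFRS towers for arithmetic hyperbolic lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Gamma$ be an arithmetic lattice in ${\rm PU}(n,1)$ defined by a hermitian form over a CM field $E$ with maximal totally real subfield $F$. Suppose that $F$ has a prime $\mathfrak p$ above $2$ which is unramified in $E$ and satisfies $F_{\mathfrak p}\neq\mathbb Q_2$. We prove that $\Gamma$ is virtually RFRS, by means of a tower of congruence subgroups. The required first homology comes from the coherent cohomology of a line bundle of index one on an abelian variety in characteristic $2$, which we lift to characteristic zero with two different CM types. We obtain three applications. Firstly, there are RFRS, and hence left-orderable, cocompact lattices in ${\rm PU}(n,1)$ for every $n$. Secondly, arithmetic real hyperbolic lattices of the second type have congruence RFRS towers in all dimensions, provided that $2$ does not split completely in their field of definition. Thirdly, the corresponding closed $3$-manifolds fiber over the circle on a congruence cover.
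\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $\Gamma$ be a group and let $\rad\Gamma$ be the kernel of $\Gamma\to H_1(\Gamma,\Q)$. An \emph{RFRS tower} is a descending chain $\Gamma=\Gamma_0\supset\Gamma_1\supset\cdots$ of normal subgroups of finite index, with trivial intersection, such that $\rad\Gamma_j\subset\Gamma_{j+1}$ for all $j$. A group with such a tower is called RFRS (residually finite rationally solvable). This paper is concerned with two questions about an arithmetic lattice in $\PU(n,1)$ or $\PO(n,1)$: is it virtually RFRS, and can the tower be formed from congruence subgroups?

The notion is due to Agol \cite{agol}, who showed that it forces a hyperbolic $3$-manifold to fiber virtually. Kielak \cite{kielak} and Fisher \cite{fisher} proved algebraic analogues in all dimensions; see \cite{kielak-survey} for a survey. The standard way to verify the property is to embed a subgroup of finite index in a right-angled Coxeter group. This works for lattices defined by quadratic forms, by Bergeron--Haglund--Wise \cite{bhw}, and for all hyperbolic $3$-manifolds of finite volume, by Agol \cite{agol-haken} and Wise \cite{wise}. It gives no control on congruence properties, and it leaves out two large families. Cocompact lattices in $\PU(n,1)$, $n\geq2$, admit no such embedding, cf.\ Py \cite{py}. For the real hyperbolic lattices of the second type, which are defined by skew-hermitian forms over quaternion division algebras, none is known beyond dimension three. On the other hand, congruence subgroups with positive first Betti number have long been available, by Kazhdan \cite{kazhdan} for hermitian forms and by Li--Millson \cite{li-millson} and Raghunathan--Venkataramana \cite{rv} for the second type.

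The closest earlier work is that of Agol--Stover \cite{agol-stover}, who initiated the study of congruence RFRS towers. They construct such a tower from a suitable congruence subgroup whose first homology has no $p$-torsion. This hypothesis is verified example by example. They treat ${\rm O}(4,1;\Z)$, and thereby infinitely many arithmetic $3$-manifolds, and they find an RFRS cocompact lattice in $\PU(2,1)$, addressing a question of Friedl--Vidussi \cite{fv} on K\"ahler groups. We know of no published example in $\PU(n,1)$ for $n\geq3$, and of none of the second type in $\PO(n,1)$ for $n\geq5$. Here we answer both questions affirmatively in all dimensions, under a local condition on the field of definition and without any hypothesis on homology.

\smallskip

Let $E$ be a CM field with maximal totally real subfield $F$, and let $V$ be a hermitian space over $E$ which has signature $(n,1)$ at one real place of $F$ and is positive definite at the others. Let $p$ be a prime number such that $E$ contains a root of unity $\zeta$ of order $p$. One may always take $p=2$, and this is the main case. Assume that $\fp$ is a prime of $F$ above $p$ such that
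$$
\fp\ \text{ is unramified in } E \qquad\text{and}\qquad F_\fp\neq\Q_p .
$$
After adding a positive line to $V$ if necessary, we may choose a lattice in $V$ which is self-dual at $\fp$. Write $\Gamma(\fa)\subset\SU(V)$ for the principal congruence subgroups. Our main result, Thm.\ \ref{thm:main}, says that there is a non-zero ideal $\fn$ of $\cO_F$ such that
$$
\rad\Gamma(\fa)\ \subset\ \Gamma(\fa\fp)\qquad\text{for every non-zero ideal }\fa\subset\fn .
$$
In particular, the groups $\Gamma(\fn\fp^j)$, $j\geq0$, form an RFRS tower.

\smallskip

The proof runs as follows. The group $\Gamma=\Gamma(\fa)$ acts on a power $\cA$ of an abelian scheme with complex multiplication by $E$. It preserves a line bundle $\cL$ which, because of the signature of $V$, has cohomology in degree one only. A finite flat subgroup $\cH\subset\cA$ therefore gives an extension
$$
0\to H^0(\cH,\cL)\to H^1(\cA,\cI_\cH\cL)\to H^1(\cA,\cL)\to0 .
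$$
If $\Gamma$ acts trivially on both ends, it acts on the middle through a torsion-free abelian group. So $\rad\Gamma$ acts trivially, and it continues to do so in characteristic $p$. There the automorphism $\zeta$ is unipotent, and in Sect.\ \ref{sect:index} we show that it acts non-trivially on the extension. The fact that $\zeta$ commutes with $\gamma\in\Gamma$ then yields the identity
$$
Q_\gamma-1=\zeta g_\gamma-g_\gamma .
$$
Here $g_\gamma$ measures the action of $\gamma$ on the extension, while $Q_\gamma$ is a quadratic function on torsion points which records congruence information about $\gamma$.

A single $\cA$ is not enough to exploit this identity. In Sect.\ \ref{sect:cm} we find two CM types whose reductions are isogenous and whose Dieudonn\'e modules are neighbours; this is where $F_\fp\neq\Q_p$ is used. For $\gamma\in\rad\Gamma$, the function $g_\gamma$ then vanishes on two different subgroups $H_1$ and $H_2$ of one abelian variety. In Sect.\ \ref{sect:identity} we deduce that the pairing attached to $Q_\gamma$ is trivial on $H_1\times H_2$, and in Sect.\ \ref{sect:main} that $\gamma\equiv1$ modulo $\fa\fp$.

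Several ingredients have precedents. Kings--Sprang \cite{kings-sprang} obtain cohomology classes of arithmetic groups from the equivariant coherent cohomology of abelian schemes, using the Poincar\'e bundle. Our extension is an algebraic counterpart of Kazhdan's theta classes, although we need no comparison with them. The use of $\zeta$ is an instance of Smith theory, and the comparison of CM types through the Lie types of their reductions is a technique of Chai--Conrad--Oort \cite{cco}.

\smallskip

Sect.\ \ref{sect:compl} contains the applications. Cor.\ \ref{cor:complex} treats complex hyperbolic lattices. For real hyperbolic lattices of the first or second type the field $E$ is at our disposal, and the only remaining condition is that $2$ does not split completely in $F$; see Cor.\ \ref{cor:real}. The quaternion algebra is arbitrary, and may be ramified at every prime above $2$. In dimension three we obtain fibered congruence covers with arbitrarily many fibered faces, cf.\ Cor.\ \ref{cor:three}. We do not decide the two questions for all cocompact arithmetic lattices; Sect.\ \ref{sect:limits} lists the cases which our theorem does not reach.

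\section{Notation and conventions}

\subsection{}\label{sect:rad}
A homomorphism from a group $\Gamma$ to a torsion-free abelian group is trivial on $\rad\Gamma$. If $\Delta\subset\Gamma$, then $\rad\Delta\subset\Delta\cap\rad\Gamma$. Hence the intersection of an RFRS tower with a subgroup is again an RFRS tower. A non-trivial subgroup of $\Gamma_0$ lies in some $\Gamma_j$ but not in $\Gamma_{j+1}$, so it has non-zero image in $H_1(\Gamma_j,\Q)$. Thus every non-trivial finitely generated subgroup of an RFRS group maps onto $\Z$. In particular, RFRS groups are torsion-free, and they are left-orderable by Burns--Hale \cite{burns-hale}.

\subsection{}\label{sect:fields}
Until the end of Sect.\ \ref{sect:main}, $E$ is a CM field with maximal totally real subfield $F$, and $\zeta\in E$ is a root of unity of prime order $p$. We fix a prime $\fp$ of $F$ above $p$, with ramification index $e$ and residue degree $f$ over $\Q$, and assume that
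\begin{equation}\label{eq:hyp}
\fp\text{ is unramified in }E\quad\text{and}\quad ef\geq2 .
\end{equation}
We choose a totally positive $\varpi\in\cO_F$ with $\ord_\fp\varpi=1$. As $\fp$ is unramified in $E$, we may also choose $\varepsilon\in\cO_E$ such that $\varepsilon+\bar\varepsilon$ is totally positive and prime to $\fp$.

\subsection{}\label{sect:herm}
Let $r=n+1\geq2$. Let $V=E^r$, with the hermitian form $h=\diag(h_1,\dots,h_r)$, where the $h_j\in\cO_F$ are prime to $\fp$. We assume that $h$ has signature $(n,1)$ at one real place of $F$ and is positive definite at the others. Put $\U(h)=\{\gamma\in\GL_r(\cO_E):{}^t\bar\gamma h\gamma=h\}$. This group contains $\zeta$ in its center. For a non-zero ideal $\fa\subset\cO_F$ let
$$
\Gamma(\fa)=\{\gamma\in\U(h):\ \det\gamma=1,\ \gamma\equiv1 \bmod \fa\cO_E\}.
$$

\subsection{}
Let $k=\overline{\mathbb F}_p$, let $W$ be its ring of Witt vectors and $\sigma$ the Frobenius. We fix embeddings of $\overline\Q$ into $\C$ and into an algebraic closure of $W[1/p]$. By $\cO$ we denote the ring of integers of a sufficiently large finite extension of $W[1/p]$; its residue field is $k$. Dieudonn\'e modules are covariant, with operators $\mathsf F$ and $\mathsf V$.

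\subsection{}\label{sect:mumford}
Line bundles on abelian schemes are rigidified along the zero section. We use the following facts from Mumford \cite[\S16]{mumford}. A non-degenerate line bundle on an abelian variety has cohomology in exactly one degree, its \emph{index}. The index is constant in families and invariant under pullback by isogenies. Over $\C$ it is the number of negative eigenvalues of the associated hermitian form, and the dimension of the cohomology is the absolute value of the Pfaffian of the Riemann form. Consequently, a line bundle of index one on an abelian scheme over $\cO$ has cohomology in degree one only, and this cohomology is free and commutes with base change.

\section{Line bundles of index one and extension classes}\label{sect:index}

In this section $X$ is an abelian scheme over $S=\Spec k$ or $S=\Spec\cO$, and $\mu:X\to X^\vee$ is a homomorphism, not necessarily symmetric.

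\subsection{The action of an automorphism over its fixed points}
Let $\cP$ be the Poincar\'e biextension of $X\times X^\vee$. Put $\cP_\mu=(1\times\mu)^*\cP$, and let $\cL_\mu$ be the restriction of $\cP_\mu$ to the diagonal of $X\times X$. The homomorphism $X\to X^\vee$ attached to $\cL_\mu$ is $\mu+\mu^\vee$. For a homomorphism $\varphi:X'\to X$ there is a unique isomorphism of biextensions $(\varphi\times\varphi)^*\cP_\mu\cong\cP_{\varphi^\vee\mu\varphi}$. Hence the group
$$
\Aut(X,\mu)=\{\gamma\in\Aut(X):\gamma^\vee\mu\gamma=\mu\}
$$
acts on $\cP_\mu$ and on $\cL_\mu$, compatibly with pullback by equivariant homomorphisms.

Let $\gamma\in\Aut(X,\mu)$ and $X^\gamma=\ker(\gamma-1)$. Over $X^\gamma\times X^\gamma$, the element $\gamma$ acts on $\cP_\mu$ by a bimultiplicative morphism $\beta^\mu_\gamma:X^\gamma\times X^\gamma\to\Gm$. Over $X^\gamma$ it acts on $\cL_\mu$ by the function $Q_\gamma(x)=\beta_\gamma^\mu(x,x)$. Since $\cP_{\mu+\mu^\vee}$ is the product of $\cP_\mu$ and its pullback under the exchange of factors, we have
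\begin{equation}\label{eq:quadratic}
\frac{Q_\gamma(x+y)}{Q_\gamma(x)Q_\gamma(y)}=\beta^\mu_\gamma(x,y)\,\beta^\mu_\gamma(y,x)=\beta_\gamma^{\mu+\mu^\vee}(x,y).
\end{equation}

\begin{lem}\label{lem:biext}
Let $H,H'\subset X^\gamma$ be finite flat subgroup schemes. Then $\beta^\mu_\gamma$ is trivial on $H\times H'$ if and only if $(\gamma-1)^\vee\mu$ factors as
$$
X\to X/H'\to (X/H)^\vee\to X^\vee,
$$
where the outer maps are the canonical ones.
\end{lem}

\begin{proof}
Let $\delta:X/H\to X$ be induced by $\gamma-1$. The factorization exists if and only if $\delta^\vee\mu$ kills $H'$. Let $y$ be a point of $H'$ with values in an $S$-scheme, and base change to that scheme. The restriction of $\cP_\mu$ to $X\times\{y\}$ is a commutative extension $G$ of $X$ by $\Gm$, with class $\mu(y)$. The element $\gamma$ induces an automorphism $\tilde\gamma$ of $G$ which is the identity on $\Gm$. So $\tilde\gamma-1$ descends to a homomorphism $\theta:X\to G$ lifting $\gamma-1$. It is the only such lift, as $\Hom(X,\Gm)=0$, and its restriction to $H$ is $\beta^\mu_\gamma(\cdot,y)$. This restriction is therefore trivial if and only if $\delta$ lifts to $G$, that is, if and only if $\delta^*G$ splits. The class of $\delta^*G$ is $\delta^\vee\mu(y)$.
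\end{proof}

\subsection{The extensions $\cE(Z)$}
From now on assume that $\cL=\cL_\mu$ has index one. Let $Z\subset X$ be a closed subscheme which is finite and flat over $S$, with ideal sheaf $\cI_Z$. Putting $\cE(Z)=H^1(X,\cI_Z\cL)$, we get an exact sequence
\begin{equation}\label{eq:ext}
0\to H^0(Z,\cL)\to\cE(Z)\to H^1(X,\cL)\to0 .
\end{equation}
If $\varphi:X'\to X$ is an isogeny which maps $Z'$ into $Z$, then $\varphi^*$ maps \eqref{eq:ext} to the sequence for $(X',\varphi^*\cL,Z')$. In particular, the stabilizer of $Z$ in $\Aut(X,\mu)$ acts on \eqref{eq:ext}.

\begin{lem}\label{lem:lift}
Let $S=\Spec\cO$. Let $\Gamma\subset\Aut(X,\mu)$ be a subgroup which acts trivially on $Z$, on $\cL|_Z$ and on $H^1(X,\cL)$. Then $\rad\Gamma$ acts trivially on the space $\cE(Z_k)$ attached to the special fiber.
\end{lem}

\begin{proof}
The map $\gamma\mapsto\gamma-1$ is a homomorphism from $\Gamma$ to the torsion-free abelian group $\Hom_\cO(H^1(X,\cL),H^0(Z,\cL))$. So $\rad\Gamma$ acts trivially on $\cE(Z)$. Both ends of \eqref{eq:ext} are free and commute with base change, whence $\cE(Z)\otimes_\cO k=\cE(Z_k)$.
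\end{proof}

\subsection{An automorphism of order $p$}

\begin{prop}\label{prop:smith}
Let $S=\Spec k$ and suppose that $\mu$ is divisible by $p$. Let $\zeta\in\Aut(X,\mu)$ have order $p$ and finitely many fixed points. Let $Z$ be a finite $\zeta$-stable subscheme supported at the origin. Then there are a $\zeta$-invariant section $u\in H^0(Z,\cL)$ which generates $\cL|_Z$, and an element $z\in\cE(Z)$, such that
$$
\zeta z-z=u .
$$
\end{prop}

\begin{proof}
Write $\mu=p\mu'$. Then $\zeta$ preserves $\mu'$, and $\cL=\cL_{\mu'}^{\otimes p}$ equivariantly. Choose an affine open set which contains the fixed points of $\zeta$ and on which $\cL_{\mu'}$ is trivial. Let $U_0$ be the intersection of its translates under $\langle\zeta\rangle$. The product of the $p$ translates of a generator of $\cL_{\mu'}|_{U_0}$ is a $\zeta$-invariant generator $u_0$ of $\cL|_{U_0}$. Put $u=u_0|_Z$.

Complete $U_0$ to a cover of $X$ by $\zeta$-stable affine open sets $U_1,\dots,U_l$ without fixed points. Let $(C^\bullet,d)$ be the alternating \v Cech complex of $\cL$ for this cover, and put $R=k[\langle\zeta\rangle]$. An affine scheme on which $\zeta$ acts freely is an \'etale Galois cover of its quotient, so it carries a function of trace $1$. By Higman's criterion, the sections of an equivariant line bundle on it form a projective $R$-module. Hence $C^j$ is projective for all $j\geq1$.

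Let $K=\ker(C^1\to C^2)$. Since $\cL$ has index one, the sequence
$$
0\to K\to C^1\to C^2\to\dots\to C^l\to0
$$
is exact. So $K$ is projective, and therefore free, over the local ring $R$. In a free $R$-module every invariant element lies in the image of $\zeta-1$. View $u_0$ as an element of $C^0$ whose components on $U_1,\dots,U_l$ vanish. Then $du_0\in K$ is invariant, so $du_0=\zeta\tilde z-\tilde z$ for some $\tilde z\in K$.

As $Z$ is disjoint from $U_1,\dots,U_l$, the \v Cech complex of $\cI_Z\cL$ agrees with $C^\bullet$ in positive degrees. Thus $\cE(Z)$ is a quotient of $K$, and the class of $du_0$ is the image of $u$ in \eqref{eq:ext}. Let $z$ be the class of $\tilde z$.
\end{proof}

\section{Two CM liftings of one isogeny class}\label{sect:cm}

\subsection{CM types and Lie types}
We recall some standard facts, for which we refer to \cite{cco}. For every CM type $\Phi$ of $E$ there is an abelian variety over $\overline\Q$ with complex multiplication by $\cO_E$ of type $\Phi$. It has good reduction, and so defines an abelian scheme $\cB$ over $\cO$, with special fiber $B$. It has a polarization $\lambda$ which is \emph{$E$-antilinear}, meaning that $a^\vee\lambda=\lambda\bar a$ for $a\in\cO_E$.

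Let $T$ be the set of ring homomorphisms $\cO_E/\fp\cO_E\to k$. By \eqref{eq:hyp} it has $2f$ elements, and each of them is induced by exactly $e$ embeddings of $E$ into $\overline\Q$. Complex conjugation $\tau\mapsto\bar\tau$ has no fixed point in $T$, and the $\sigma$-orbits in $T$ correspond to the primes of $E$ above $\fp$. The Dieudonn\'e module $M(B)$ of $B[\fp^\infty]$ is free of rank one over
$$
(\cO_E\otimes_{\cO_F}\cO_{F_\fp})\otimes_{\Z_p}W=\prod_{\tau\in T}W_\tau ,
$$
and each $W_\tau$ is a discrete valuation ring with uniformizer $\varpi$. Writing $M(B)=\bigoplus_\tau M_\tau$, we have
\begin{equation}\label{eq:lie}
\mathsf V M_{\sigma\tau}=\varpi^{a_\tau}M_\tau ,
\end{equation}
where $a_\tau$ is the number of elements of $\Phi$ which induce $\tau$. Indeed, $M(B)/\mathsf VM(B)$ is the Lie algebra of $B[\fp^\infty]$.

By a \emph{Lie type} we mean a function $a:T\to\{0,\dots,e\}$ with $a_\tau+a_{\bar\tau}=e$. Every Lie type arises from a CM type, whose part away from $\fp$ may be prescribed. Call $a$ \emph{mixed} if on each $\sigma$-orbit it is neither identically $0$ nor identically $e$. In that case \eqref{eq:lie} shows that $\mathsf F$ and $\mathsf V$ are topologically nilpotent. So $B[\fp^\infty]$ and its dual are connected.

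\subsection{Neighbouring Lie types}
Fix $\tau_0\in T$. Put $\nu_{\tau_0}=1$, $\nu_{\bar\tau_0}=-1$, and $\nu_\tau=0$ for all other $\tau$.

\begin{lem}\label{lem:types}
There is a mixed Lie type $a$ such that $a'_\tau=a_\tau+\nu_{\sigma\tau}-\nu_\tau$ is again a Lie type.
\end{lem}

\begin{proof}
Since $\nu_{\bar\tau}=-\nu_\tau$, we only have to ensure that $0\leq a'_\tau\leq e$.

Let $f\geq2$ and $\tau_1=\sigma^{-1}\tau_0$. The elements $\tau_0,\tau_1,\bar\tau_0,\bar\tau_1$ are distinct, and $a'$ agrees with $a$ elsewhere. Take any Lie type with $a_{\tau_0}=e$ and $a_{\tau_1}=0$. It is mixed, and $a'_{\tau_0}=e-1$, $a'_{\tau_1}=1$.

Let $f=1$, so that $e\geq2$ and $T=\{\tau_0,\bar\tau_0\}$. If $\fp$ splits in $E$, then $a'=a$, and we take $a_{\tau_0}=1$. If $\fp$ is inert, then $T$ is a single orbit, and we take $a_{\tau_0}=e$. This gives $a_{\bar\tau_0}=0$ and $a'_{\tau_0}=e-2$.
\end{proof}

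Choose CM types $\Phi_1$ and $\Phi_2$ which have Lie types $a$ and $a'$ and agree away from $\fp$. Let $\cB_1,\cB_2$ be corresponding abelian schemes, with special fibers $B_1,B_2$. Put
$$
M=M(B_1),\qquad M'=\bigoplus_{\tau\in T}\varpi^{\nu_\tau}M_\tau\ \subset M[1/p].
$$
Both $M/(M\cap M')$ and $M'/(M\cap M')$ have length one over $W$.

\begin{prop}\label{prop:two}
There are an $\cO_E$-linear isogeny $\varphi:B_2\to B_1$, an integer $b\geq1$, and symmetric $E$-antilinear quasi-isogenies $\lambda_i:\cB_i\to\cB_i^\vee$, $i=1,2$, with the following properties.
\begin{enumerate}
\item $\varphi(M(B_2))=\varpi^bM'$.
\item $\lambda_1$ is a positive rational multiple of a polarization and is an isomorphism on $\fp$-divisible groups. Both $M$ and $M'$ are self-dual for the pairing defined by $\lambda_1$.
\item $\lambda_2$ lifts $\varphi^\vee\lambda_1\varphi$, and $\varpi^{-2b}\lambda_2$ is an isomorphism on $\fp$-divisible groups.
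\end{enumerate}
\end{prop}

\begin{proof}
Choose models of $B_1$ and $B_2$, with their $\cO_E$-actions, over a finite field $\mathbb F_q$. Their Frobenius endomorphisms are elements $\pi_i\in\cO_E$ with $\pi_i\bar\pi_i=q$. For a prime $\fP$ of $E$ above $p$, the Shimura--Taniyama formula \cite[Lemme 5]{tate-bourbaki} says that $\ord_\fP\pi_i/\ord_\fP q$ is the proportion of the embeddings inducing $\fP$ which lie in $\Phi_i$. Since $a$ and $a'$ have the same sum over each $\sigma$-orbit, $\pi_1/\pi_2$ is a unit. All its conjugates have absolute value one, so it is a root of unity, and after enlarging $q$ we have $\pi_1=\pi_2$. By Tate's theorem on homomorphisms over finite fields \cite{tate}, the $E$-linear elements of $\Hom(B_2,B_1)\otimes\Q$ form an $E$-vector space of dimension one. The same then holds with $B_2$ in place of $B_1$.

A non-zero element $\varphi$ of this space maps $M(B_2)$ onto a lattice $\bigoplus\varpi^{l_\tau}M_\tau$. By \eqref{eq:lie} we have $l_{\sigma\tau}-l_\tau=a'_\tau-a_\tau$. So $l-\nu$ is constant on $\sigma$-orbits, and after multiplying $\varphi$ by an element of $E^\times$ we have $l=\nu$. Multiplying further by a sufficiently divisible positive integer gives (1).

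Let $\lambda$ be an $E$-antilinear polarization of $\cB_1$. On $\fp$-divisible groups it is the product of an isomorphism and an element of $\cO_E$. By symmetry, the ideal of this element above $\fp$ is stable under complex conjugation. As $\fp$ is unramified in $E$, it is a power of $\fp$. Dividing $\lambda$ by the corresponding power of $\varpi$ gives $\lambda_1$. The resulting perfect pairing on $M$ pairs $M_\tau$ with $M_{\bar\tau}$, and $\varpi$ is self-adjoint. Since $\nu_\tau+\nu_{\bar\tau}=0$, the lattice $M'$ is self-dual as well. This proves (2).

Finally, $\varphi^\vee\lambda_1\varphi$ differs from the reduction of an $E$-antilinear polarization of $\cB_2$ by an $E$-linear self-quasi-isogeny of $B_2$, that is, by an element of $E^\times$. So it lifts to a quasi-isogeny $\lambda_2$, which is symmetric because reduction is injective on homomorphisms. On $\fp$-divisible groups, $\lambda_2$ is the product of an isomorphism and an element of $E^\times$. The valuations of this element above $\fp$ can be read off from the special fiber, and they equal $2b$ by (1) and (2).
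\end{proof}

\subsection{The line bundles}\label{sect:bundles}
Put $\cA_i=\cB_i^r$, with special fiber $A_i$. The group $\U(h)$ acts on $\cA_i$, and $\varphi$ induces an equivariant isogeny $A_2\to A_1$, again denoted $\varphi$. Call $t\in2\cO_F$ \emph{admissible} if it is totally positive and $t\lambda_1$, $t\lambda_2$ are homomorphisms. For such $t$ put $c=\ord_\fp(pt)$ and
$$
\mu_i=\diag\big(\lambda_i\circ pt\varepsilon h_1,\ \dots,\ \lambda_i\circ pt\varepsilon h_r\big):\cA_i\to\cA_i^\vee,\qquad\cL_i=\cL_{\mu_i}.
$$
Then $\mu_i$ is divisible by $p$, and $\U(h)\subset\Aut(\cA_i,\mu_i)$. On special fibers we have $\cL_2=\varphi^*\cL_1$ equivariantly.

The homomorphism $\mu_i+\mu_i^\vee$ is given by the same formula with $\varepsilon+\bar\varepsilon$ in place of $\varepsilon$. Exactly one of the real conjugates of the $r$ numbers $pt(\varepsilon+\bar\varepsilon)h_j$ is negative. So the hermitian form of $\cL_1$ over $\C$ has exactly one negative eigenvalue. By Sect.\ \ref{sect:mumford}, both $\cL_1$ and $\cL_2$ have index one.

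The next lemma is a form of the transformation law of theta functions.

\begin{lem}\label{lem:theta}
For every admissible $t$ and $i=1,2$, some $\Gamma(\fn)$ acts trivially on $H^1(\cA_i,\cL_i)$.
\end{lem}

\begin{proof}
The module is free and the data are defined over $\overline\Q$, so we may work over $\C$. The complex torus is $V_\R/\Lambda$ for a lattice $\Lambda\subset V$. Its complex structure is multiplication by an element of $E\otimes\R$. The Riemann form of $\cL_i$ is $\omega={\rm Tr}_{E/\Q}(\xi h)$ for some $\xi\in E^\times$ with $\bar\xi=-\xi$. As $t\in2\cO_F$, the bundle $\cL_i$ is of the form $\cL_{\mu}$ with $\mu=2\mu''$ for a quasi-homomorphism $\mu''$. Pullback by multiplication by a positive integer is equivariant, and injective on cohomology in characteristic zero. We may therefore assume that $\mu''$ is a homomorphism. Then $\cL_i$ is the square of a symmetric line bundle, so its semi-character is trivial.

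The smooth sections of $\cL_i$ are thus the $\widehat\Lambda$-invariant smooth functions, with the standard central character, on the ad\`elic quotient of the Heisenberg group of $(V,\omega)$. By Weil \cite{weil}, this space is $\cS_\infty\otimes\cS_f^{\widehat\Lambda}$, where $\cS_\infty$ and $\cS_f$ are the smooth Schr\"odinger representations at infinity and at the finite places, and rational symplectic transformations act through the Weil representation. The metaplectic cover has a continuous splitting over the ad\`elic points of the unitary group of $V$ which extends the canonical splitting over the rational points; see \cite[Prop.\ 3.1.1]{gr}. Hence $\gamma\in\Gamma(\cO_F)$ acts as $\rho_\infty(\gamma)\otimes\rho_f(\gamma)$, where $\rho_\infty$ is a representation of $\SU(V_\R)$ and $\rho_f$ is a smooth representation of the finite ad\`elic points of $\SU(V)$.

The Dolbeault complex of $\cL_i$ is $D^\bullet\otimes\cS_f^{\widehat\Lambda}$. Here $D^\bullet$ is the complex which computes the cohomology, with values in $\cS_\infty$, of the abelian Lie algebra of antiholomorphic tangent vectors. The group $\SU(V_\R)$ preserves the complex structure, so it acts on $D^\bullet$. The dimension of $\cS_f^{\widehat\Lambda}$ is the absolute value of the Pfaffian of $\omega$ on $\Lambda$. By Sect.\ \ref{sect:mumford}, $H^1(D^\bullet)$ is therefore a line, and the perfect group $\SU(V_\R)$ acts trivially on it. So $\Gamma(\cO_F)$ acts on $H^1$ as it acts on the finite-dimensional space $\cS_f^{\widehat\Lambda}$. Since $\rho_f$ is smooth, this space is fixed by a congruence subgroup.
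\end{proof}

\section{The commutation identity in characteristic $p$}\label{sect:identity}

\subsection{}
Let $X$, $\mu$, $\cL$ and $\zeta$ be as in Prop.\ \ref{prop:smith}. Let $H_1,H_2\subset X$ be infinitesimal $\zeta$-stable subgroup schemes, and put $H_0=H_1\cap H_2$. Assume that $H_1/H_0$ and $H_2/H_0$ are isomorphic to $\alpha_p^r$ and that $\zeta$ acts trivially on them.

\begin{prop}\label{prop:identity}
Let $\gamma\in\Aut(X,\mu)$ commute with $\zeta$ and act trivially on $H_1$, $H_2$, $\cE(H_1)$ and $\cE(H_2)$. Then $\beta_\gamma^{\mu+\mu^\vee}$ is trivial on $H_1\times H_2$.
\end{prop}

\begin{proof}
Put $H=H_1+H_2\subset X^\gamma$. Let $u\in H^0(H,\cL)$ and $z\in\cE(H)$ be given by Prop.\ \ref{prop:smith}. The element $\gamma$ acts trivially on $H^1(X,\cL)$, which is a quotient of $\cE(H_1)$. Hence
$$
\gamma z-z=g_\gamma u
$$
for a function $g_\gamma$ on $H$. The operators $\gamma-1$ and $\zeta-1$ on $\cE(H)$ commute. Applying their product to $z$ gives $\gamma u-u=\zeta(g_\gamma u)-g_\gamma u$. Since $u$ is a $\zeta$-invariant generator, we obtain
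\begin{equation}\label{eq:identity}
Q_\gamma-1=\zeta g_\gamma-g_\gamma\qquad\text{on }H .
\end{equation}
Now map to $\cE(H_i)$ for $i=1,2$. As $\gamma$ acts trivially there, we have $g_\gamma|_{H_i}=0$ and $Q_\gamma|_{H_i}=1$.

Pull \eqref{eq:identity} back by the addition map $H_1\times H_2\to H$. Let $g$ be the pullback of $g_\gamma$, and let $\beta$ be the restriction of $\beta_\gamma^{\mu+\mu^\vee}$ to $H_1\times H_2$. By \eqref{eq:quadratic},
\begin{equation}\label{eq:identity2}
\beta-1=\zeta g-g .
\end{equation}
Let $R_i$ be the coordinate ring of $H_i$, with maximal ideal $\fm_i$, and let $I_i\subset R_i$ be the ideal of $H_0$. Addition maps $H_0\times H_2$ into $H_2$ and $H_1\times H_0$ into $H_1$. Therefore
$$
g\in(I_1\otimes R_2)\cap(R_1\otimes I_2)=I_1\otimes I_2 .
$$
By \eqref{eq:identity2}, $\beta-1$ also lies in $I_1\otimes I_2$. Being bimultiplicative, $\beta$ descends to $H_1/H_0\times H_2/H_0$.

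The map $H_i\to H_i/H_0$ is flat and its fiber over the origin is $H_0$. So $\Omega_i=I_i/\fm_iI_i$ is the cotangent space of $H_i/H_0$ at the origin, and $\zeta$ acts trivially on it. Thus \eqref{eq:identity2} shows that $\beta-1$ has image zero in $\Omega_1\otimes\Omega_2$. This image is the differential of the homomorphism, defined by $\beta$, from $H_1/H_0$ to the Cartier dual of $H_2/H_0$. Both groups are isomorphic to $\alpha_p^r$. A homomorphism between them is given by a matrix over $k$, and so is determined by its differential. Hence $\beta=1$.
\end{proof}

\section{RFRS towers of principal congruence subgroups}\label{sect:main}

\subsection{}
We can now combine the two liftings with the identity of the previous section.

\begin{thm}\label{thm:main}
Let $E$ be a CM field with maximal totally real subfield $F$, and suppose that $E$ contains a root of unity of prime order $p$. Let $\fp$ be a prime of $F$ above $p$ which is unramified in $E$ and satisfies $F_\fp\neq\Q_p$. Let $h$ and $\Gamma(\fa)$ be as in Sect.\ \ref{sect:herm}. Then there is a non-zero ideal $\fn\subset\cO_F$ with the following properties.
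\begin{enumerate}
\item $\rad\Gamma(\fa)\subset\Gamma(\fa\fp)$ for every non-zero ideal $\fa\subset\fn$.
\item The groups $\Gamma(\fn\fp^j)$, $j\geq0$, form an RFRS tower.
\end{enumerate}
\end{thm}

\begin{proof}
Assertion (2) follows at once from (1), which we prove in four steps.

\smallskip

\emph{Step 1: The choice of $\fn$.}
Fix an admissible element $t_0$, cf.\ Sect.\ \ref{sect:bundles}. Then $t_0\varpi$ is admissible too, and the two corresponding values of $c$ have opposite parity. By Lem.\ \ref{lem:theta} we may choose $\fn$ such that, for both $t\in\{t_0,t_0\varpi\}$, the group $\Gamma(\fn)$ acts trivially on $H^1(\cA_1,\cL_1)$ and $H^1(\cA_2,\cL_2)$, and $\ord_\fp\fn\geq c+2b$.

Let $\fa\subset\fn$ and $m=\ord_\fp\fa$. Take the value of $t$ for which $c\equiv m \bmod 2$, and put
$$
s=s_1=\frac{m+c}{2},\qquad s_2=s+b,\qquad\cH_i=\cA_i[\fp^{s_i}] .
$$
Note that $1\leq s_1<s_2\leq m$.

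\smallskip

\emph{Step 2: The action in characteristic zero.}
Let $\gamma\in\Gamma(\fa)$. It acts trivially on $\cH_i$, since $s_i\leq m$. We claim that $\beta^{\mu_i}_\gamma$ is trivial on $\cH_i\times\cH_i$. By Lem.\ \ref{lem:biext}, we must show that the quasi-homomorphism $\cA_i/\cH_i\to(\cA_i/\cH_i)^\vee$ induced by $(\gamma-1)^\vee\mu_i$ is a homomorphism. It commutes with $\cO_F$ and is integral away from $\fp$. On $\fp$-divisible groups, identify $\cA_i/\cH_i$ with $\cA_i$ by means of $\varpi^{s_i}$. The map then becomes $\varpi^{-2s_i}(\gamma-1)^\vee\mu_i$. Now $\gamma-1$ is divisible by $\varpi^m$. By Prop.\ \ref{prop:two}, $\mu_1$ is divisible by $\varpi^c$ and $\mu_2$ by $\varpi^{c+2b}$. As $2s_1=m+c$ and $2s_2=m+c+2b$, the claim follows.

So $\Gamma(\fa)$ acts trivially on $\cL_i|_{\cH_i}$. By Lem.\ \ref{lem:lift}, $\rad\Gamma(\fa)$ acts trivially on $\cE(A_i[\fp^{s_i}])$ for $i=1,2$.

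\smallskip

\emph{Step 3: Passage to a single abelian variety.}
Let $\gamma\in\rad\Gamma(\fa)$. Consider the subgroup schemes
$$
H_1=A_1[\fp^{s}],\qquad H_2=\varphi\big(A_2[\fp^{s+b}]\big)
$$
of $X=A_1$. They are $\cO_E$-stable and $\gamma$ acts trivially on them. By Step 2, $\gamma$ acts trivially on $\cE(H_1)$, and hence on $H^1(A_1,\cL_1)$. So for $z\in\cE(H_2)$, the element $\gamma z-z$ lies in $H^0(H_2,\cL_1)$. By Step 2 again, its pullback to $A_2[\fp^{s+b}]$ vanishes. The map $A_2[\fp^{s+b}]\to H_2$ is faithfully flat, so $\gamma z=z$. Thus $\gamma$ acts trivially on $\cE(H_2)$ as well.

By Prop.\ \ref{prop:two}, the Dieudonn\'e modules of $H_1$ and $H_2$ are $(\varpi^{-s}M/M)^r$ and $(\varpi^{-s}M'/M)^r$. Hence each $H_i/(H_1\cap H_2)$ is the $r$-th power of a group scheme of order $p$ with an action of $\cO_E$. Since the Lie type $a$ is mixed, $H_1$ and $H_2$ are infinitesimal and this group scheme is $\alpha_p$. It is killed by a prime of $E$ above $\fp$. Such a prime contains $\zeta-1$, so $\zeta$ acts trivially on it. Finally, $\zeta-1$ is an isogeny of $A_1$, and $\zeta$ commutes with $\gamma$. Prop.\ \ref{prop:identity} therefore shows that $\beta_\gamma^{\mu_1+\mu_1^\vee}$ is trivial on $H_1\times H_2$. By the symmetry in \eqref{eq:quadratic}, it is also trivial on $H_2\times H_1$.

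\smallskip

\emph{Step 4: The congruence.}
The elements $h_j$ and $\varepsilon+\bar\varepsilon$ are prime to $\fp$. So by Prop.\ \ref{prop:two}, the pairing on $M^r[1/p]$ defined by $\mu_1+\mu_1^\vee$ is $\varpi^c$ times a pairing for which $M^r$ and $M'^r$ are both self-dual. The Dieudonn\'e lattices at $\fp$ of $X/H_1$ and $X/H_2$ are $\varpi^{-s}M^r$ and $\varpi^{-s}M'^r$. Put
$$
Y=\varpi^{c-2s}(\gamma-1)=\varpi^{-m}(\gamma-1).
$$
Lem.\ \ref{lem:biext}, applied to $\mu_1+\mu_1^\vee$ and the pairs $(H_1,H_2)$ and $(H_2,H_1)$, gives
$$
YM^r\subset M'^r\qquad\text{and}\qquad YM'^r\subset M^r .
$$
The $\tau_0$-component of the first inclusion says that the entries of $Y$ lie in $\varpi W_{\tau_0}$. The $\bar\tau_0$-component of the second says that they lie in $\varpi W_{\bar\tau_0}$. Every prime of $E$ above $\fp$ underlies $\tau_0$ or $\bar\tau_0$. Hence $\gamma\equiv1\bmod\fp^{m+1}\cO_E$, that is, $\gamma\in\Gamma(\fa\fp)$.
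\end{proof}

\section{Complements}\label{sect:compl}

We now translate Thm.\ \ref{thm:main} into statements about hyperbolic lattices. Let $\Delta$ be an arithmetic lattice defined by an algebraic group $G$ over $F$. A subgroup of $\Delta$ is a \emph{congruence subgroup} if it contains the intersection of $\Delta$ with the image of a congruence subgroup of $G(F)$. We say that $\Delta$ \emph{has a congruence RFRS tower} if there is an RFRS tower $\Delta_0\supset\Delta_1\supset\cdots$ of congruence subgroups of $\Delta$.

\subsection{Complex hyperbolic lattices}

\begin{cor}\label{cor:complex}
Let $E$ be a CM field with a prime $\fp$ as in Thm.\ \ref{thm:main}. Let $V$ be any hermitian space over $E$ which has signature $(n,1)$ at one real place and is positive definite at the others. Then every arithmetic lattice in $\PU(n,1)$ defined by $\SU(V)$ has a congruence RFRS tower. In particular, it has a left-orderable congruence subgroup.
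\end{cor}

\begin{proof}
Let $V'$ be the orthogonal sum of $V$ and a totally positive line, chosen so that the determinant of $V'$ has even valuation at $\fp$. Since $\fp$ is unramified in $E$, this determinant is a local norm, and so $V'\otimes F_\fp$ has an orthonormal basis. By approximation, orthogonalization and scaling, $V'$ has an orthogonal basis whose norms lie in $\cO_F$ and are prime to $\fp$. Apply Thm.\ \ref{thm:main} to $V'$ and intersect the tower with $\SU(V)$. By Sect.\ \ref{sect:rad}, this is an RFRS tower of congruence subgroups. Its members are torsion-free, so they inject into $\PU(n,1)$. It remains to intersect their images with the given lattice.
\end{proof}

These lattices are cocompact, because $F\neq\Q$. For example, let $F$ be any totally real field in which $2$ does not split completely, and let $d>0$ be an integer with $d\equiv3\bmod4$. Then the corollary applies to $E=F(\sqrt{-d})$ with $p=2$, for all $n$ and all $V$.

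\subsection{Real hyperbolic lattices}

\subsubsection{}\label{sect:secondtype}
Let $F$ be totally real and $n\geq2$. Let $G$ be the special orthogonal group of a central simple $F$-algebra of degree $n+1$ with orthogonal involution. Assume that the algebra is split at the real places, and that the involution has signature $(n,1)$ at one of them and is definite at the others. Over a number field such an algebra has index at most two. So $G$ is the group either of a quadratic form over $F$ (\emph{first type}), or of a skew-hermitian form over a quaternion division algebra $D$ (\emph{second type}). For $n\neq3,7$, every arithmetic lattice in $\PO(n,1)$ arises in this way, cf.\ \cite{li-millson}.

\begin{cor}\label{cor:real}
Suppose that $2$ does not split completely in $F$. Then every arithmetic lattice in $\PO(n,1)$ of the first or second type over $F$ has a congruence RFRS tower.
\end{cor}

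\begin{proof}
We use the embedding of $G$ in a unitary group, as in \cite{rv}. Choose a prime $\fp$ above $2$ with $F_\fp\neq\Q_2$. By weak approximation there is a totally imaginary quadratic extension $E/F$ which is inert at $\fp$ and, for the second type, at the primes where $D$ ramifies. For the first type, extend the quadratic form to a hermitian form $h$ over $E$.

For the second type, $E$ embeds in $D$, and $D=E\oplus Ej$ with $jx=\bar xj$ for $x\in E$. View the skew-hermitian $D$-module as an $E$-vector space of dimension $n+1$. Composing its form with the projection $D\to E$ gives a skew-hermitian form over $E$. This form is non-degenerate, since $Ej$ contains no non-zero right ideal of $D$. Multiplying it by a non-zero element of $E$ of trace zero gives a hermitian form $h$.

In both cases $G$ is connected and semisimple and preserves $h$, so $G\subset\SU(h)$ as $F$-groups. At a real place, the underlying representation of $G$ is the complexified standard representation, which is irreducible. Its invariant hermitian forms are thus unique up to a real scalar. After multiplying $h$ by an element of $F^\times$ with suitable signs, $h$ has signature $(n,1)$ at one place and is positive definite at the others. The proof of Cor.\ \ref{cor:complex}, with $p=2$, gives an RFRS tower of congruence subgroups of $\SU(h)$. Intersect it with $G(F)$ and conclude as before.
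\end{proof}

\subsubsection{}
Let $\Delta$ be as in Cor.\ \ref{cor:real}, with $n$ odd. Then $\Delta$ is cocompact and all its $\ell^2$-Betti numbers vanish, cf.\ \cite{lueck}. Fisher \cite{fisher}, extending Kielak \cite{kielak}, has shown that a virtually RFRS group of type ${\rm FP}_l(\Q)$ whose $\ell^2$-Betti numbers vanish up to degree $l$ has a subgroup of finite index which maps onto $\Z$ with kernel of type ${\rm FP}_l(\Q)$. Hence $\Delta$ has a subgroup of finite index which maps onto $\Z$ with kernel of type ${\rm FP}_n(\Q)$.

\subsection{Fibered congruence covers of $3$-manifolds}
The following statement requires neither a totally geodesic surface nor a condition on the invariant quaternion algebra.

\begin{cor}\label{cor:three}
Let $N$ be a closed orientable arithmetic hyperbolic $3$-manifold. Suppose that its invariant trace field is a quadratic extension of a totally real field $F$ in which $2$ does not split completely. Then there is a tower of congruence covers $N_j\to N$ such that $N_j$ fibers over the circle for all large $j$. Moreover, the number of fibered faces of the Thurston norm ball of $N_j$ tends to infinity.
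\end{cor}

\begin{proof}
Let $K$ be the invariant trace field and $C$ the invariant quaternion algebra. The group ${\rm Res}_{K/F}\,{\rm SL}_1(C)$ is the spin group of an $F$-algebra of degree $4$ with orthogonal involution, cf.\ \cite[\S15]{kmrt}. Its real points are ${\rm SL}_2(\C)$ at one place of $F$ and $\SU(2)\times\SU(2)$ at the others. So $\pi_1N$ is a lattice as in Sect.\ \ref{sect:secondtype}, and Cor.\ \ref{cor:real} gives an RFRS tower $\Delta_j=\pi_1N_j$. The spin covering is a morphism of $F$-groups, so the $N_j$ are congruence covers also in the usual sense, defined by orders of $C$.

We claim that $b_1(N_j)\to\infty$. Otherwise there is an $i$ such that $H_1(N_j,\Q)\to H_1(N_i,\Q)$ is an isomorphism for all $j\geq i$. Then $\Delta_j\cap\rad\Delta_i=\rad\Delta_j\subset\Delta_{j+1}$. By induction $\rad\Delta_i$ lies in every $\Delta_j$, so $\Delta_i$ is abelian, which is absurd.

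By Agol \cite[Thm.\ 5.1]{agol}, every non-zero class in $H^1(N_i,\Z)$ pulls back, in some finite cover, into the closed cone over a fibered face. The cover produced in his proof is a member of the given RFRS tower, as is also noted in \cite[Sect.\ 1]{agol-stover}. So $N_j$ fibers for large $j$.

The Thurston norm ball of $N_i$ is a compact symmetric polytope \cite{thurston}, so it has at least $2b_1(N_i)$ faces of top dimension. Choose an integral class in the open cone over each of them. For large $j$, each of these classes pulls back into the closed cone over a fibered face of $N_j$. The norm is not additive on any two of them, and pullback multiplies the norm by the degree of the cover, by Gabai \cite[Cor.\ 6.13]{gabai}. Hence these fibered faces are distinct.
\end{proof}

\subsection{The remaining cases}\label{sect:limits}
The condition $F_\fp\neq\Q_p$ cannot be dropped from Thm.\ \ref{thm:main}. If $F=\Q$ and $n\geq2$, then every $\Gamma(\fa)$ contains an integral Heisenberg group, and so is not RFRS, as observed in \cite{agol-stover}.

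We make no claim about cocompact lattices outside our hypotheses. These are the complex hyperbolic lattices over CM fields without a prime as in \eqref{eq:hyp}, those defined by non-commutative division algebras, and the real hyperbolic lattices over fields in which $2$ splits completely. Nor do we treat the lattices in dimensions $3$ and $7$ which are of neither the first nor the second type.

\end{document}
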